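\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Pp}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{\Large\bfseries Derivation of the Vlasov--Stokes--Fokker--Planck system from inertial rigid spheres on every finite time interval}
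\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the three-dimensional Vlasov--Stokes--Fokker--Planck system from $N$ rigid spheres of radius of order $1/N$ moving in a Stokes fluid. The spheres translate and rotate with inertia of order one, each is subject to an independent Brownian force, and the hydrodynamic interaction is the exact one, lubrication included. For independent initial data with any bounded, compactly supported phase-space density, we obtain propagation of chaos in total variation and convergence of the fluid velocity, at an algebraic rate, on every finite time interval. When the noise vanishes slowly with $N$, the limit is the Vlasov--Stokes system. No monokinetic, smallness or separation hypothesis is made. The proof compares the spheres with a modified system whose drifts are bounded. Marginal bounds for that system control the near field, and positivity of the Oseen tensor controls the far field. Pairs of spheres that almost touch are allowed, and we show that no third sphere ever comes close to them.
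\end{abstract}

\section{Introduction}

A cloud of small inertial particles in a viscous fluid is usually described by a kinetic equation coupled to the fluid through a drag force. Deriving this description from the motion of rigid bodies is a long-standing problem. To our knowledge, it has been done only when the inertia tends to zero or the initial velocities are monokinetic. Theorem~\ref{thm:main} gives a derivation for general velocity distributions, on every finite interval, when each particle also feels a Brownian force. Theorem~\ref{thm:vanishing} lets this force tend to zero.

\subsection{The models}

Let $R=1/(6\pi N)$ and let $B_i$ be the closed ball of radius $R$ centered at $X_i\in\R^3$. Each ball is homogeneous with mass $1/N$, and the viscosity is one. In this scaling the drag on a particle and the total feedback on the fluid are both of order one. We describe the motion of $B_i$ by $U_i=(V_i,W_i)\in\R^6$, which corresponds to the rigid velocity field
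\[
 \theta_i[U_i](x)=V_i+\sqrt{5/2}\,R^{-1}W_i\times(x-X_i)
\]
and to the kinetic energy $|U_i|^2/(2N)$. Set
\[
 \cH=\{\varphi\in L^6(\R^3;\R^3):\nabla\varphi\in L^2,\ \dv\varphi=0\},
 \qquad \langle\varphi,\psi\rangle=\int_{\R^3}\nabla\varphi:\nabla\psi .
\]
For disjoint balls, the fluid velocity $u_N=u_N[U]$ is the element of least norm in $\cH$ that equals $\theta_i[U_i]$ on each $B_i$. It solves the Stokes equations outside the balls, with no-slip boundary conditions. The resistance matrix is defined by
\[
 U'\cdot\cR(X)U=N\langle u_N[U'],u_N[U]\rangle,
 \qquad (F_i,G_i)=(\cR(X)U)_i .
\]
Thus $-F_i/N$ is the hydrodynamic force on $B_i$, and $-G_i/N$ is the normalized torque. Given $g\in\R^3$ and $\sigma>0$, Newton's equations read
\begin{equation}\label{eq:particles}
 \dd X_i=V_i\dd t,\qquad
 \dd V_i=(g-F_i)\dd t+\sqrt{2\sigma}\dd\beta_i,\qquad
 \dd W_i=-G_i\dd t,
\end{equation}
where the $\beta_i$ are independent Brownian motions in $\R^3$. The matrix $\cR$ is locally Lipschitz on the set of disjoint configurations, as one sees by transporting fields with volume-preserving diffeomorphisms that translate the balls. Hence \eqref{eq:particles} has a unique maximal solution. We denote its lifetime by $\zeta$, and put $\zeta=0$ if two balls meet initially.

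The limit is the Vlasov--Stokes--Fokker--Planck system
\begin{equation}\label{eq:limit}
 \left\{\begin{aligned}
 &\partial_tf+v\cdot\nabla_xf+\dv_v\bigl((g+u-v)f\bigr)=\sigma\Delta_vf,\qquad f(0)=f_0,\\
 &-\Delta u+\nabla p=j_f-\rho_fu,\qquad \dv u=0,
 \end{aligned}\right.
\end{equation}
with $\rho_f=\int f\dd v$ and $j_f=\int vf\dd v$. For $\sigma=0$ it is the Vlasov--Stokes system. A \emph{solution} on $[0,T]$ is a pair $(f,u)$ such that $u\in L^\infty(0,T;\cH\cap W^{1,\infty})$ solves the second line of \eqref{eq:limit}, and $f(t)$ is the law at time $t$ of
\begin{equation}\label{eq:reference}
 \dd\bar X=\bar V\dd t,\qquad
 \dd\bar V=\bigl(g+u(t,\bar X)-\bar V\bigr)\dd t+\sqrt{2\sigma}\dd\beta,
 \qquad(\bar X,\bar V)(0)\sim f_0 .
\end{equation}

\paragraph{Notation.}
We write $Z_i=(X_i,V_i)$, and $\bar Z_i$ for the solution of \eqref{eq:reference} with datum $Z_i(0)$ and noise $\beta_i$. The law of $\bar Z_i$ on $C([0,T];\R^6)$ is $\mathbf f$. The law of the path $(Z_1,\dots,Z_k)$ on $[0,T]$ is $\mathbf F_{N,k}$, where the path is replaced by a cemetery point if $\zeta\le T$. The usual augmentation of the natural filtration is $(\cF_t)$. The Oseen tensor is
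\[
 \Phi(y)=\frac1{8\pi}\Bigl(\frac{I}{|y|}+\frac{y\otimes y}{|y|^3}\Bigr).
\]
We use $\|\cdot\|_q$ for Lebesgue norms, and $q'=q/(q-1)$.

\subsection{Main results}

\begin{assumption}[Initial data]\label{ass:data}
The probability density $f_0$ on $\R^6$ is bounded and compactly supported. The $Z_i(0)$ are independent with law $f_0$, and independent of the Brownian motions. The $W_i(0)$ are deterministic and satisfy $|W_i(0)|\le1$.
\end{assumption}

Under this assumption, \eqref{eq:limit} has a unique solution on every $[0,T]$; see Proposition~\ref{prop:limit}.

\begin{theorem}\label{thm:main}
Let Assumption~\ref{ass:data} hold, and let $\sigma>0$ and $T>0$. There are $C_T\ge1$ and $\gamma_T>0$ such that, for every $N\ge2$, the following statements hold with probability at least $1-C_TN^{-\gamma_T}$:
\begin{gather}
 \zeta>T,\qquad
 \#\Bigl\{i:\sup_{t\le T}|Z_i(t)-\bar Z_i(t)|>N^{-\gamma_T}\Bigr\}\le N^{1/2},\label{eq:main-paths}\\
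 \sup_{y\in\R^3}\|u_N-u\|_{L^2((0,T)\times B(y,1))}\le C_TN^{-\gamma_T}.\label{eq:main-fluid}
\end{gather}
Moreover,
\begin{equation}\label{eq:main-TV}
 \|\mathbf F_{N,k}-\mathbf f^{\otimes k}\|_{\mathrm{TV}}\le C_T\sqrt k\,N^{-\gamma_T},
 \qquad 1\le k\le N.
\end{equation}
The constants depend only on $T,g,f_0,\sigma$, and are uniform for $\sigma$ in compact subsets of $(0,\infty)$.
\end{theorem}

\begin{remark}
Since $N^2R^2$ is of order one, one expects a few pairs of spheres to be on a collision course during $[0,T]$. Lubrication then changes their velocities by an amount of order one. Such events are not excluded in the theorem, and they account for the exceptional labels in \eqref{eq:main-paths}.
\end{remark}

\begin{theorem}[Vanishing noise]\label{thm:vanishing}
Let Assumption~\ref{ass:data} hold and let $T>0$. Let $(f^0,u^0)$ solve \eqref{eq:limit} with $\sigma=0$, and let $\bar Z_i^0$ be its characteristic starting at $Z_i(0)$. There is a positive sequence $\sigma_N^*\to0$ with the following property. If $\sigma=\sigma_N\to0$ and $\sigma_N\ge\sigma_N^*$, then $\Pp(\zeta>T)\to1$, and
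\[
 \frac1N\sum_{i=1}^N\min\Bigl\{1,\sup_{t\le T}|Z_i-\bar Z^0_i|\Bigr\}
 +\sup_y\|u_N-u^0\|_{L^2((0,T)\times B(y,1))}\longrightarrow0
\]
in probability. In particular, the empirical measure converges to the Vlasov--Stokes solution $f^0$.
\end{theorem}

\begin{remark}
The noise is used in the proof, and the particle system with $\sigma=0$ is not covered. The random forces in \eqref{eq:particles} are independent. We do not treat thermal noise with covariance proportional to $\cR(X)$.
\end{remark}

\paragraph{Relation to previous work.}
For particles with prescribed positions and velocities, the Brinkman force $j_f-\rho_fu$ was obtained by homogenization. See Allaire \cite{Allaire}, Desvillettes, Golse and Ricci \cite{DGR}, Hillairet \cite{Hil18}, and, for random configurations, Carrapatoso and Hillairet \cite{CH}. These results assume information on the configuration which, in the dynamical problem, has to be propagated in time.

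For inertialess particles, Jabin and Otto \cite{JO} identified the dilute regime. H\"ofer \cite{Hof} and Mecherbet \cite{Mec} derived the transport--Stokes system. H\"ofer and Schubert \cite{HS1,HS2} treated particles whose inertia vanishes in the limit, and showed that the Vlasov--Stokes system is then a more accurate approximation. The closest result to ours is that of H\"ofer, Mecherbet and Schubert \cite{HMS}. They derive the monokinetic Vlasov--Stokes equations with nonvanishing inertia and no noise. Their initial velocities are given by a Lipschitz function of position, and the time interval is limited by its Lipschitz constant.

With Brownian forces, Flandoli, Leocata and Ricci \cite{FLR} obtained a Navier--Stokes--Vlasov--Fokker--Planck system. In their particle model, a mollified drag law replaces the boundary value problem. For the limiting equations themselves we refer to Hamdache \cite{Ham} and H\"ofer \cite{Hof2}.

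For Langevin particles with singular pair forces, Bresch, Jabin and Soler \cite{BJS} introduced weighted estimates on the BBGKY hierarchy. Feng and Wang \cite{FW} extended them to the three-dimensional Coulomb force for short times. Jiang and Wu \cite{JW} reached every finite time. They split the force into a near and a far field, and modify the dynamics so that the far field is bounded. They then prove marginal bounds for the modified system on the whole interval, and show by coupling that the modification is rarely active.

This scheme of \cite{JW} is our starting point. Its implementation has to change, because $\cR$ is not a sum of pair interactions and blows up at contact. We obtain the marginal bounds from Girsanov's theorem for a few labels at a time, in the spirit of \cite{JTT,Lacker}. The control of the maximal distance to independent trajectories goes back to \cite{BP,LP}, and the separation of exceptional particles appears in \cite{Grass}. Positive regularizations of the Oseen tensor are classical \cite{RP}. The test field in Section~\ref{sec:lub} is of the type used in \cite{Hil07,HT,HSab} to exclude contact. The main new step is the isolation of nearly touching pairs in Section~\ref{sec:isolation}.

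\paragraph{Finite-time estimates and proof strategy.}
We mark a sphere when it first comes within a distance $r$, slightly larger than $R$, of another one. A stopping time $\tau$ records the first failure of several bounds. One of them says that marked spheres form isolated pairs. The proof that $\Pp(\tau<T)$ is small has four parts.
\begin{enumerate}[label=(\roman*)]
\item \emph{The far field.} Before $\tau$, the forces on unmarked spheres approximately solve a linear system whose matrix is the identity plus a nonnegative matrix. It follows that the flow seen by every sphere is close to $u$ (Proposition~\ref{prop:field}).
\item \emph{The modified system.} We remove the internal force of each close pair, and switch off the interaction at $\tau$. The remaining drifts are bounded in $L^2(0,T)$, which gives marginal bounds (Lemma~\ref{lem:girsanov}).
\item \emph{The near field and the pairs.} These bounds show that the near field is small, and that the pairs are few and have little energy (Lemmas~\ref{lem:near} and~\ref{lem:pairs}).
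\item \emph{Isolation.} We know almost nothing about the relative motion within a pair. However, its center of mass follows the modified system, and each sphere does so between encounters. Splitting according to the time elapsed since the last encounter, we show that no third sphere approaches (Lemma~\ref{lem:isolation}).
\end{enumerate}

Section~\ref{sec:hydro} contains the estimates on the Stokes problem, and Section~\ref{sec:modified} sets up the modified system. The theorems are proved in Section~\ref{sec:chaos}. Section~\ref{sec:lub} excludes contact, and Appendix~\ref{app:limit} treats the limiting equation.

\section{Hydrodynamic estimates for one or two spheres}\label{sec:hydro}

Fix disjoint balls and velocities $U$, and let $p_N$ be the pressure of $u_N$. With $n$ the outer normal to $B_i$ and with exterior traces, define
\[
 \cT_i(\varphi)=\int_{B_i}\nabla u_N:\nabla\varphi-\int_{\partial B_i}(\partial_nu_N-p_Nn)\cdot\varphi .
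\]
This distribution depends only on $\varphi|_{B_i}$. Integration by parts gives $\langle u_N,\varphi\rangle=\sum_i\cT_i(\varphi)$ for $\varphi\in\cH$. Consequently,
\begin{equation}\label{eq:force}
 (F_i,G_i)\cdot U_i'=N\cT_i(\theta_i[U_i']),\qquad u_N=\sum_iu_i,\qquad u_i:=\Phi*\cT_i\in\cH .
\end{equation}
For a set $Q$ of labels, put
\[
 \cT_Q=\sum_{i\in Q}\cT_i,\qquad u_Q=\sum_{i\in Q}u_i,\qquad
 w_Q=u_N-u_Q,\qquad S_Q=N^{1/2}\|\nabla u_Q\|_2 .
\]
We call $w_Q$ the ambient flow of $Q$. Let $O_Q=\bigcup_{i\in Q}B(X_i,20R)$, and write $|\varphi|_Q=\sup_{O_Q}(|\varphi|+R|\nabla\varphi|)$.

\begin{lemma}\label{lem:hydro}
Let $Q$ have one or two elements, and suppose that no other ball meets $\overline{O_Q}$. The following estimates hold with a universal constant $C$. In particular, $C$ does not depend on the gap between the spheres of $Q$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have
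\begin{equation}\label{eq:local-energy}
 \Bigl|\sum_{i\in Q}F_i\Bigr|\le CS_Q,\qquad
 \sum_{i\in Q}U_i\cdot(F_i,G_i)\ge\tfrac12S_Q^2-C|w_Q|_Q^2 .
\end{equation}
\item If $\ell=\min_{i\in Q}|x-X_i|\ge40R$, then
\begin{equation}\label{eq:decay}
 |u_Q(x)|+\ell|\nabla u_Q(x)|\le\frac{CS_Q}{N\ell}.
\end{equation}
\item If $Q=\{i\}$ and $\bar w_i$ is the average of $w_Q$ over $\partial B_i$, then
\begin{gather}
 F_i=V_i-\bar w_i,\qquad |G_i-\tfrac{10}3W_i|\le C|w_Q|_Q,\qquad
 S_Q\le C(|U_i|+|w_Q|_Q),\label{eq:faxen}\\
 \Bigl|u_i(x)-\frac1N\Phi(x-X_i)F_i\Bigr|\le\frac{CRS_Q}{N|x-X_i|^2}
 \qquad\text{for }|x-X_i|\ge40R.\label{eq:stokeslet}
\end{gather}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi$ be $C^1$ and divergence free on $O_Q$. There is $\wt\varphi\in\cH$ that equals $\varphi$ on the balls of $Q$ and satisfies $\|\nabla\wt\varphi\|_2\le CR^{1/2}|\varphi|_Q$. Indeed, if $Q$ is a singleton or its centers are at least $5R$ apart, cut off $\varphi$ between the radii $R$ and $2R$ around each center. Otherwise, cut it off between the radii $7R$ and $14R$ around one center. In both cases, correct the divergence with the Bogovskii operator of the annulus \cite[Section~III.3]{Galdi}, whose norm from $L^2$ to $\dot H^1_0$ is scale invariant. Since $\cT_Q(\varphi)=\langle u_Q,\wt\varphi\rangle$, we obtain
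\begin{equation}\label{eq:duality}
 N|\cT_Q(\varphi)|\le CS_Q|\varphi|_Q .
\end{equation}
A constant $\varphi$ gives the first bound in \eqref{eq:local-energy}. The second follows from \eqref{eq:duality} and
\begin{equation}\label{eq:energy-id}
 S_Q^2=N\cT_Q(u_N-w_Q)=\sum_{i\in Q}U_i\cdot(F_i,G_i)-N\cT_Q(w_Q).
\end{equation}
For \eqref{eq:decay}, apply \eqref{eq:duality} to $\Phi(x-\cdot)e$ and its $x$-derivatives, with $e\in\R^3$. For \eqref{eq:stokeslet}, apply it to $\Phi(x-\cdot)e-\Phi(x-X_i)e$. The last bound in \eqref{eq:faxen} follows from \eqref{eq:energy-id} and \eqref{eq:duality} with $\varphi=\theta_i[U_i]$.

The other two relations are Fax\'en's laws \cite{KK}. The flow $s_e\in\cH$ of a single sphere translating with velocity $e$ is generated by the uniform surface force of total $6\pi Re$. Hence
\[
 \cT_i(e)=\langle u_i,s_e\rangle=6\pi R\,e\cdot\frac1{4\pi R^2}\int_{\partial B_i}u_i
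 =\frac1Ne\cdot(V_i-\bar w_i).
\]
The flow of a single sphere rotating with angular velocity $\omega$ is generated by the surface force $3R^{-1}\omega\times(x-X_i)$. The same computation with this flow gives the bound on $G_i$.
\end{proof}

\section{The modified system and marginal bounds}\label{sec:modified}

Fix $T$ and $\sigma$. From now on, $C$ depends only on $T,\sigma,g,f_0$, locally uniformly in $\sigma>0$. For $0<\gamma\le1/200$, set
\begin{equation}\label{eq:parameters}
 \begin{gathered}
 a=N^{-\gamma},\qquad\delta=a^{5/4},\qquad r=N^{-1+2\gamma},\qquad d=N^{-19/20},\\
 L=C_L\sqrt{\log N},\qquad\Lambda=C_\Lambda\gamma\log N .
 \end{gathered}
\end{equation}
The constants $C_L$ and $C_\Lambda$ are chosen in Lemmas~\ref{lem:reference} and~\ref{lem:pairs}, independently of $\gamma$. The exponent $\gamma$ is chosen afterwards, small enough for Lemma~\ref{lem:isolation} and for $\Lambda\le L^2$. Finally, $N$ is large in terms of $\gamma$. Constants $C_\gamma$ may depend on $\gamma$, and $A\lesssim B$ means $A\le C_\gamma(\log N)^CB$.

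\subsection{Decomposition of the Oseen tensor}

Let $\eta$ be a smooth radial probability density supported in the unit ball, and let $\eta_a=a^{-3}\eta(\cdot/a)$. The far-field kernel $\Phi_a=\eta_a*\eta_a*\Phi$ has a nonnegative Fourier symbol. It satisfies
\begin{equation}\label{eq:kernel}
 |\nabla^l\Phi_a(y)|\le C(a+|y|)^{-1-l}\quad(l\le2),\qquad
 |\Phi-\Phi_a|(y)\le C\min\{|y|^{-1},a^2|y|^{-3}\}.
\end{equation}
The near field is measured by
\[
 \kappa(y)=\min\{r^{-1},|y|^{-1},a^2|y|^{-3}\}.
\]
Radial integration gives
\begin{equation}\label{eq:kappa}
 \|\kappa\|_{6/5}+\|\Phi-\Phi_a\|_{6/5}\le Ca^{3/2},\qquad
 \|\kappa\|_2\le Ca^{1/2},\qquad \|\kappa\|_\infty\le Na^2 .
\end{equation}
For the independent trajectories, put $\bar F_j=\bar V_j-u(t,\bar X_j)$ and
\[
 e_1(t)=\sup_x\Bigl|\frac1N\sum_{j}\Phi_a(x-\bar X_j)\bar F_j-u(t,x)\Bigr|,\qquad
 \Theta(t)=\sup_x\frac1N\sum_j(a+|x-\bar X_j|)^{-2}.
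\]
Let $C_*=4\pi\|\rho_f\|_{L^\infty}+3$, and let $\Omega_0$ be the event that all initial distances $|X_i-X_j|$ exceed $d$.

\begin{lemma}\label{lem:reference}
If $C_L$ is large, then with probability at least $1-C_\gamma a^{1/2}$ the event $\Omega_0$ occurs and, for all $t\le T$,
\begin{equation}\label{eq:S0}
 \max_i|\bar V_i(t)|<L/2,\qquad\Theta(t)<C_*,\qquad\int_0^te_1^2<\delta^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $\Pp(\Omega_0^c)\le CN^2d^3$. Since $u$ is bounded, $\sup_t|\bar V_i|$ has Gaussian tails. Thus the first bound fails with probability at most $N^{-1}$ if $C_L$ is large.

At fixed $(t,x)$, the average defining $\Theta$ has mean at most $C_*-2$, and its summands lie in $[0,a^{-2}]$. By Hoeffding's inequality, it exceeds $C_*-1$ with probability at most $e^{-2Na^4}$. When the speeds are bounded by $L$, this average is $CLa^{-3}$-Lipschitz in $(t,x)$, and is at most one for $|x|\ge CL$. A net of mesh $N^{-1}$ gives the second bound.

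The average in $e_1$ has mean $\Phi_a*(j_f-\rho_fu)$. By \eqref{eq:kappa} and Proposition~\ref{prop:limit}, this differs from $u=\Phi*(j_f-\rho_fu)$ by at most $Ca^{3/2}$. To estimate its fluctuation, use the inequality $\|\varphi\|_\infty\le C\|\nabla\varphi\|_{H^1}$ for $\varphi\in L^6$, independence, and $\|\nabla\Phi_a\|_{H^1}^2\le Ca^{-3}$. We find $\E e_1(t)^2\le C(a^3+N^{-1}a^{-3})\le Ca^3$. Markov's inequality gives the third bound.
\end{proof}

\subsection{The stopping time}

Let $\tau_i$ be the first time $t<\zeta$ at which $|X_i-X_j|\le r$ for some $j\ne i$, with $\tau_i=\infty$ if there is none. We call $i$ \emph{fresh} at time $t$ if $t<\tau_i$, and \emph{marked} otherwise. Set
\begin{gather*}
 Q_i(t)=\{j:|X_j(t)-X_i(t)|\le r\},\qquad
 \Delta(t)=\max_i\sup_{s\le t\wedge\tau_i}|Z_i(s)-\bar Z_i(s)|,\\
 \nu(t)=\sup_x\frac1N\sum_{j:\,\tau_j\ge t}\kappa(x-X_j(t)).
\end{gather*}
On $\Omega_0^c$, put $\tau=0$. On $\Omega_0$, let $\tau$ be the minimum of $T$, of $\zeta$, and of the first time at which one of the following conditions fails.
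\begin{enumerate}[label=(S\arabic*),start=0]
\item The inequalities \eqref{eq:S0} hold.
\item $\Delta(t)<a$, and $|U_i(t\wedge\tau_i)|<L$ for all $i$.
\item $\nu(t)<\delta$.
\item At most $N^{5\gamma}$ labels are marked.
\item For each marked $i$, only one label $j\ne i$ satisfies $\min_{[\tau_i,t]}|X_i-X_j|\le d$.
\item For each marked $i$, we have $|U_i(t)|^2+\int_{\tau_i}^tS_{Q_i(s)}^2\dd s<\Lambda$.
\end{enumerate}
For each condition, the set of times at which it fails contains its infimum. Hence some condition fails at $\tau$ whenever $\Omega_0$ occurs and $\tau<T\wedge\zeta$. Proposition~\ref{prop:contact} shows, using only estimates valid on $[0,\tau)$, that $\tau<\zeta$ almost surely on $\Omega_0$. All events below are tacitly intersected with $\Omega_0$.

Suppose that $\tau_i\le\tau$, and let $j$ be at distance $r$ from $i$ at time $\tau_i$. Then $\tau_j=\tau_i$. Otherwise $j$ would have been marked earlier by a label other than $i$, and (S4) would fail for $j$ shortly before $\tau_i$, because $r<d$. Thus every label with $\tau_i\le\tau$ takes part in an event
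\[
 A_{ij}=\{\tau_i=\tau_j\le\tau,\ |X_i(\tau_i)-X_j(\tau_i)|=r\}.
\]
If $\tau_i<\tau$, then $j$ is unique, and we call it the \emph{partner} of $i$.

For $t<\tau$, the sets $Q_i(t)$ partition the labels into \emph{clusters}. Each cluster is either a \emph{single} or a \emph{close pair} of partners, and Lemma~\ref{lem:hydro} applies to it. A marked sphere is at distance greater than $d$ from every sphere except its partner. Also, $|U_i|\le L$ for all $i$.

\subsection{The ambient flow}

For $t<\tau$, let $m_1(t)$ be the maximum of $S_Q$ over singles, and $m_2(t)$ its maximum over close pairs. An empty maximum is zero. Put $e_2=N^{5\gamma-1/20}m_2$. By (S3), (S5) and $\gamma\le1/200$,
\begin{equation}\label{eq:e2}
 \int_0^\tau e_2^2\le N^{15\gamma-1/10}\Lambda\le\delta^2 .
\end{equation}
Let $I=I(t)$ be the set of fresh labels, and define
\[
 u^a(x)=\frac1N\sum_{j\in I}\Phi_a(x-X_j)F_j,\qquad
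 E=L\Delta+L\delta+e_1+e_2 .
\]

\begin{proposition}\label{prop:field}
For $t<\tau$, every cluster $Q$ and every $i\in Q$,
\begin{equation}\label{eq:field}
 \|u^a-u\|_\infty+\sup_{B(X_i,20R)}\bigl(|w_Q-u(t,X_i)|+R|\nabla w_Q|\bigr)\le CE,
 \qquad m_1\le C(L+e_1+e_2).
\end{equation}
Moreover, with $K_0=2T\|u\|_{L^\infty}^2+1$,
\begin{equation}\label{eq:K0}
 \int_0^\tau E^2\le CL^2a^2,\qquad\int_0^\tau\max_Q|w_Q|_Q^2\le K_0,\qquad
 \sup_{t<\tau}\max_i|W_i(t\wedge\tau_i)|\le C .
\end{equation}
Condition \textup{(S1)} does not fail at $\tau$.
\end{proposition}

\begin{proof}
Let $x\in B(X_i,20R)$. We first estimate the contribution of the marked clusters other than $Q$ to $w_Q(x)$ and $R\nabla w_Q(x)$. By \eqref{eq:decay}, those at distance greater than $d$ contribute at most
\[
 CN^{5\gamma}(m_1+m_2)/(Nd)\le C(\delta m_1+e_2).
\]
The only other possibility is the partner of $i$. If it is not in $Q$, it is a single and contributes at most $Cm_1/(Nr)\le C\delta m_1$.

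Next, let $j\in I\setminus\{i\}$ and $y=X_i-X_j$, so that $|y|>r$. By \eqref{eq:decay}, \eqref{eq:stokeslet} and \eqref{eq:kernel},
\[
 \Bigl|u_j(x)-\frac1N\Phi_a(y)F_j\Bigr|+R|\nabla u_j(x)|
 \le\frac{Cm_1}N\Bigl(\kappa(y)+\frac R{|y|^2}\Bigr)
 \le\frac{Cm_1}N\Bigl(\kappa(y)+\frac R{a^2}\Bigr).
\]
We sum over $j$ using (S2). If $i\in I$, the term $j=i$ in $u^a(X_i)$ is at most $Cm_1/(Na)$. Altogether,
\begin{equation}\label{eq:near-removed}
 |w_Q(x)-u^a(X_i)|+R|\nabla w_Q(x)|\le C(\delta m_1+e_2).
\end{equation}

We now compare $u^a$ with $\bar u^a(x)=N^{-1}\sum_{j\in I}\Phi_a(x-X_j)\bar F_j$. We have $|\bar F_j|\le L$, and $|X_j-\bar X_j|\le\Delta\le a$ for $j\in I$. Hence \eqref{eq:kernel}, (S0) and (S3) give
\begin{equation}\label{eq:ubar}
 \|\bar u^a-u\|_\infty\le CL\Delta\Theta+CLN^{5\gamma-1}a^{-1}+e_1\le CE .
\end{equation}
Let $D_i=F_i-\bar F_i$ for $i\in I$. By \eqref{eq:faxen}, \eqref{eq:near-removed} and \eqref{eq:ubar},
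\[
 D_i+\frac1N\sum_{j\in I}\Phi_a(X_i-X_j)D_j
 =V_i-\bar V_i+u(t,\bar X_i)-\bar u^a(X_i)+O(\delta m_1+e_2)=O(E+\delta m_1).
\]
The matrix $(\Phi_a(X_i-X_j))_{i,j\in I}$ is positive semidefinite. Multiplying by $D_i/N$ and summing, we obtain
\[
 \Bigl(\frac1N\sum_{i\in I}|D_i|^2\Bigr)^{1/2}\le C(E+\delta m_1).
\]
The Cauchy--Schwarz inequality and the bound on $\Theta$ then give $\|u^a-\bar u^a\|_\infty\le C(E+\delta m_1)$. Together with \eqref{eq:near-removed} and \eqref{eq:ubar}, this proves the first inequality in \eqref{eq:field} with $E+\delta m_1$ in place of $E$.

The last bound in \eqref{eq:faxen} now yields $m_1\le C(L+E+\delta m_1)$. Since $\delta\to0$, the last term can be absorbed. Thus $m_1\le C(L+e_1+e_2)$ and $\delta m_1\le CE$, which proves \eqref{eq:field}.

The first two bounds in \eqref{eq:K0} follow from (S0), (S1), \eqref{eq:e2} and \eqref{eq:field}. The third follows from the second and the equation for $W_i$, by \eqref{eq:faxen}.

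Finally, while $i$ is fresh,
\[
 \frac{\dd}{\dd t}(V_i-\bar V_i)=-(V_i-\bar V_i)+\bar w_i-u(t,\bar X_i).
\]
Therefore $\Delta(t)\le C\int_0^tE$, and Gronwall's inequality gives
\[
 \Delta(\tau)\le Ce^{CL}L\delta=N^{o(1)}a^{5/4}<a .
\]
Also $|U_i(\tau\wedge\tau_i)|\le L/2+a+C<L$.
\end{proof}

\subsection{Marginal bounds}

Define $b_i(t)=0$ for $t\ge\tau$. For $t<\tau$, put
\[
 b_i=\begin{cases}\bar w_i,&Q_i(t)=\{i\},\\[1mm]
 \frac12(V_i+V_j-F_i-F_j),&Q_i(t)=\{i,j\},\ j\ne i.\end{cases}
\]
We also use the shortened drift $b_i\ind_{\{t<\tau_i\}}$. By \eqref{eq:K0}, \eqref{eq:local-energy} and (S5),
\begin{equation}\label{eq:cost}
 \int_0^{T\wedge\tau_i}|b_i|^2\le K_0,\qquad
 \int_0^T|b_i|^2\le K_0+C\Lambda\le K_1\gamma\log N,
\end{equation}
where $K_1$ is independent of $\gamma$. With either choice of drift, set $\wt\beta_i=\beta_i+(2\sigma)^{-1/2}\int_0^tb_i$, and define the \emph{modified system} on $[0,T]$ by
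\begin{equation}\label{eq:modified}
 \dd\wt X_i=\wt V_i\dd t,\qquad
 \dd\wt V_i=(g-\wt V_i)\dd t+\sqrt{2\sigma}\dd\wt\beta_i,\qquad\wt Z_i(0)=Z_i(0).
\end{equation}
Comparing \eqref{eq:modified} with \eqref{eq:particles} and \eqref{eq:fax\en}, we find the following properties.
\begin{enumerate}[label=(M\arabic*)]
\item For either drift, $\wt Z_i=Z_i$ on $[0,\tau\wedge\tau_i]$.
\item For the full drift, $\wt X_i+\wt X_j=X_i+X_j$ on $[0,\tau]$ whenever $A_{ij}$ occurs.
\item For the full drift, fix $t'<t$. On the event that $t\le\tau$ and $i$ is a single throughout $(t',t)$,
\begin{equation}\label{eq:restart}
 X_i(t)=\Xi_i+\sqrt{2\sigma}\int_{t'}^t(1-e^{s-t})\dd\wt\beta_i(s),
\end{equation}
where $\Xi_i$ is an affine function of $Z_i(t'\wedge\tau)$, and hence is $\cF_{t'}$-measurable.
\end{enumerate}

\begin{lemma}\label{lem:girsanov}
Let $J$ be a set of labels, and let $K$ be the bound in \eqref{eq:cost} for the chosen drift. There is a probability $\wt\Pp$, equal to $\Pp$ on $\cF_0$, under which the $\wt\beta_i$, $i\in J$, are independent $(\cF_t)$-Brownian motions. For $q>1$ and every nonnegative $\cF_T$-measurable $\Psi$,
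\begin{equation}\label{eq:girsanov}
 \E\Psi\le e^{q|J|K/(4\sigma)}\bigl(\wt\E\Psi^{q'}\bigr)^{1/q'} .
\end{equation}
\end{lemma}

\begin{proof}
Novikov's condition holds by \eqref{eq:cost}, so Girsanov's theorem provides $\wt\Pp$. Its inverse density is $\dd\Pp/\dd\wt\Pp=\exp(M_T-\frac12\langle M\rangle_T)$, where $M$ is a continuous $\wt\Pp$-martingale with $\langle M\rangle_T\le|J|K/(2\sigma)$. The $q$-th moment of this density is at most $\exp(q^2|J|K/(4\sigma))$. Apply H\"older's inequality.
\end{proof}

Probabilities under $\wt\Pp$ will be estimated in two ways.

\emph{Integration over initial positions.} For $i\in J$, the path $\wt X_i$ is the sum of $X_i(0)$ and a function of $(V_i(0),\wt\beta_i)$. The density $f_0$ is bounded by a constant times the indicator of a product of two balls. At the cost of a factor $C^{|J|}$, we may therefore take the $X_i(0)$ to be uniform in a ball, and independent of each other and of the paths $\wt V_j$.

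\emph{Integration over recent noise.} Condition on $\cF_{t'}$ and on the entire paths $\wt\beta_l$, $l\in J\setminus\{i\}$. The right-hand side of \eqref{eq:restart} is then an isotropic Gaussian with variance at least $(t-t')^3/C$. It lies in a given ball of radius $\ell$ with probability at most
\begin{equation}\label{eq:gaussian}
 C\ell^3(t-t')^{-9/2}.
\end{equation}

\section{Propagation of chaos on a fixed time interval}\label{sec:chaos}

\subsection{The near field}

\begin{lemma}\label{lem:near}
The probability that \textup{(S2)} fails at $\tau$ is at most $C_\gamma N^{-1}$.
\end{lemma}

\begin{proof}
Use the shortened drifts. For distinct $j_1,\dots,j_l$, Lemma~\ref{lem:girsanov} with $q=6$ and integration over initial positions give
\[
 \E\prod_{s=1}^l\kappa(x-\wt X_{j_s}(t))\le C^l\|\kappa\|_{6/5}^l\le C^la^{3l/2}.
\]
In the expansion of the $n$-th power of the empirical average, each repeated index costs a factor $\|\kappa\|_\infty/N\le a^2$. Thus
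\begin{equation}\label{eq:near-moment}
 \E\Bigl(\frac1N\sum_j\kappa(x-\wt X_j(t))\Bigr)^n\le C_na^{3n/2}.
\end{equation}
Suppose that $\nu(\tau)\ge\delta$. The positions lie in $B(0,CL)$, and $\kappa\le a^2$ outside the unit ball. So the supremum defining $\nu(\tau)$ is attained in $B(0,CL+1)$. The function $\kappa$ is $CN^2$-Lipschitz, and the speeds are at most $L$.

Take a net of mesh $N^{-3}$ in $[0,T]\times B(0,CL+1)$. By (M1), the average in \eqref{eq:near-moment} is at least $\delta/2$ at some point $(t,x)$ of the net with $t\le\tau$. At each point, this has probability at most $C_na^{n/4}$. The net has at most $N^{13}$ points, so it suffices to take $n\ge56/\gamma$.
\end{proof}

\subsection{Number and energy of the pairs}

Define the $\cF_t$-measurable event
\[
 \cC_{ij}(t)=\bigl\{|\wt X_i(s)-\wt X_j(s)|\le3Lr\text{ for some }s\in r\mathbb Z\cap[0,t]\bigr\},
 \qquad\cC_{ij}=\cC_{ij}(T).
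\]
By (M1) and the speed bound, $A_{ij}\cap\{\tau_i\le t\}\subset\cC_{ij}(t)$. Integration over $X_j(0)$ gives
\begin{equation}\label{eq:Cij}
 \wt\Pp(\cC_{ij})\le Cr^{-1}(Lr)^3\lesssim r^2 .
\end{equation}

\begin{lemma}\label{lem:pairs}
We have $\Pp(A_{ij})\lesssim N^{-2+17\gamma/4}$. If $C_\Lambda$ is large, independently of $\gamma$, then the probability that \textup{(S3)} or \textup{(S5)} fails at $\tau$ is at most $C_\gamma N^{-\gamma/2}$.
\end{lemma}

\begin{proof}
Use Lemma~\ref{lem:girsanov} with $J=\{i,j\}$, the shortened drifts and $q=12/\gamma$. Then \eqref{eq:Cij} gives $\Pp(A_{ij})\lesssim r^2N^{\gamma/4}$, which is the first claim. By Markov's inequality, (S3) fails at $\tau$ with probability $\lesssim N^{-3\gamma/4}$.

Under $\wt\Pp$, the variables $\sup_t|\wt V_i|$ and $\sup_t|\wt V_j|$ have Gaussian tails. They are not affected by the integration over $X_j(0)$. Hence, for a constant $C_1$ independent of $\gamma$,
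\[
 \wt\Pp\Bigl(\cC_{ij}\cap\Bigl\{\sup_{t\le T}(|\wt V_i|^2+|\wt V_j|^2)>C_1\gamma\log N\Bigr\}\Bigr)\lesssim r^2N^{-6\gamma}.
\]
Put $y=|U_i|^2+|U_j|^2$. Apply \eqref{eq:girsanov}, sum over $(i,j)$, and use the bound on $W_i$ in \eqref{eq:K0}. Outside an event of probability $\lesssim N^{-7\gamma/4}$, we have $y(\tau_i)\le C_1\gamma\log N+C$ whenever $A_{ij}$ occurs.

On $A_{ij}\in\cF_{\tau_i}$, the set $\{i,j\}$ is a union of clusters during $[\tau_i,\tau)$. Let
\[
 M_t=2\sqrt{2\sigma}\int_{\tau_i}^{t\wedge\tau}(V_i\cdot\dd\beta_i+V_j\cdot\dd\beta_j),
 \qquad\xi=\sup_{t\ge\tau_i}\bigl(M_t-\tfrac12\langle M\rangle_t\bigr).
\]
We have $\dd\langle M\rangle\le8\sigma y\dd t$. It\^o's formula, \eqref{eq:local-energy} and \eqref{eq:K0} give, for $\tau_i\le t\le\tau$,
\[
 y(t)+\int_{\tau_i}^t\sum_{\text{clusters }Q\subset\{i,j\}}S_Q^2
 \le y(\tau_i)+CK_0+C\int_{\tau_i}^t(1+y)+\xi .
\]
By Gronwall's inequality, the left-hand side is at most $C(y(\tau_i)+1+\xi)$.

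The exponential martingale inequality gives $\Pp(\xi>6\gamma\log N\mid\cF_{\tau_i})\le N^{-6\gamma}$ on $A_{ij}$. We sum this against the bound on $\Pp(A_{ij})$. Outside a further event of probability $\lesssim N^{-7\gamma/4}$, every quantity in (S5) is at most $C_2\gamma\log N$ up to time $\tau$. Here $C_2$ depends on neither $\gamma$ nor $C_\Lambda$. Take $C_\Lambda=2C_2$.
\end{proof}

\subsection{Isolation of the pairs}\label{sec:isolation}

\begin{lemma}\label{lem:isolation}
If $\gamma$ is small, the probability that \textup{(S4)} fails at $\tau$ is at most $C_\gamma N^{-1/25}$.
\end{lemma}

\begin{proof}
If (S4) fails at $\tau$, there are distinct labels $i,j,l$ such that $A_{ij}$ occurs and
\begin{equation}\label{eq:violation}
 |X_i(\tau)-X_l(\tau)|\le d .
\end{equation}
Either $\tau_l\ge\tau$, or $\tau_l<\tau$ and $l$ has a partner $m\notin\{i,j\}$. Call the corresponding events $D_{ijl}$ and $D_{ijlm}$. We estimate them under $\wt\Pp$, using the full drifts and taking for $J$ the set of labels involved.

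Define the \emph{age} of the pair $\{i,j\}$ as $\tau-t_{ij}$, where $t_{ij}$ is the last time in $[0,\tau]$ at which $|X_i-X_j|\le r$. The age is used only to cover the events above by other events, and all conditioning will be at deterministic times. Put $Y=(\wt X_i+\wt X_j)/2$. By (M2), $Y$ is the true center of mass on $[0,\tau]$. If the age is at most $\ell$, with $\ell\ge d$, then
\begin{equation}\label{eq:age}
 |X_i(\tau)-Y(\tau)|\le CL\ell .
\end{equation}

\emph{Step 1: the event $D_{ijl}$.} Here $X_l=\wt X_l$ on $[0,\tau]$ by (M1). Let $\ell_*=d^{4/7}$.

Suppose first that the age is at most $\ell_*$. By \eqref{eq:violation} and \eqref{eq:age}, we have $|Y(t)-\wt X_l(t)|\le CL\ell_*$ for some $t\in\ell_*\mathbb Z\cap[0,T]$. The event $\cC_{ij}$ also occurs. Integrating over $X_l(0)$ and then $X_j(0)$, we bound the probability by
\[
 \lesssim\ell_*^{-1}\cdot\ell_*^3\cdot r^2=r^2d^{8/7}.
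\]

Otherwise, the age lies in $(\ell,2\ell]$ for some $\ell=2^n\ell_*\le T$, $n\ge0$. Let $t\in d\mathbb Z\cap(\tau-d,\tau]$, and put $t'=t-\ell/2$. Then $t'>t_{ij}$, and the following three statements hold:
\[
 \cC_{ij}(t')\text{ occurs},\qquad|Y(t')-\wt X_l(t')|\le CL\ell,\qquad|X_i(t)-\wt X_l(t)|\le CLd .
\]
For fixed $\ell$ and $t$, the first two define an event in $\cF_{t'}$ of probability $\lesssim r^2\ell^3$. In the third, $X_i(t)$ is given by \eqref{eq:restart}. After this substitution, its conditional probability is $\lesssim d^3\ell^{-9/2}$ by \eqref{eq:gaussian}. There are at most $C/d$ values of $t$, so the total for this $\ell$ is
\[
 \lesssim r^2d^2\ell^{-3/2}\le r^2d^{8/7}.
\]
Summing over the $O(\log N)$ values of $\ell$, we obtain
\begin{equation}\label{eq:three}
 \wt\Pp(D_{ijl})\lesssim r^2d^{8/7}.
\end{equation}

\emph{Step 2: the event $D_{ijlm}$.} Let $\ell_n=d^{\,3^{-n}}$ for $0\le n\le3$. There are now two ages. Hence, for some $n\in\{0,1,2\}$, neither of them lies in $(\ell_n,\ell_{n+1}]$.

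Represent the pair $\{i,j\}$ by $Y$ if its age is at most $\ell_n$, and by $X_i$ otherwise. Represent $\{l,m\}$ in the same way, by $Y'=(\wt X_l+\wt X_m)/2$ or by $X_l$. Let $t\in\ell_n\mathbb Z\cap(\tau-\ell_n,\tau]$. By \eqref{eq:violation} and \eqref{eq:age}, the two representatives are within $CL\ell_n$ of each other at time $t$. We fix $n$, $t$ and the choice of representatives.

Suppose that both representatives are centers of mass. The events $\cC_{ij}$ and $\cC_{lm}$ depend on the initial positions only through $X_i(0)-X_j(0)$ and $X_l(0)-X_m(0)$. Integrating first over $X_l(0)+X_m(0)$ gives a probability $\lesssim r^4\ell_n^3$.

Otherwise, we may assume by symmetry that $X_i$ is a representative. Then $t'=t-\ell_{n+1}/2>t_{ij}$, so $\cC_{ij}(t')$ occurs and $X_i(t)$ is given by \eqref{eq:restart}. Condition on $\cF_{t'}$, $\wt\beta_l$ and $\wt\beta_m$. This determines $\cC_{ij}(t')$ and $\cC_{lm}$. It also determines the other representative at time $t$, which is either $Y'(t)$ or the expression \eqref{eq:restart} for $l$. By \eqref{eq:gaussian} and \eqref{eq:Cij}, the probability is
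\[
 \lesssim r^4\ell_n^3\ell_{n+1}^{-9/2}=r^4\ell_n^{3/2}.
\]
There are at most $C/\ell_n$ values of $t$, and $\ell_n\le d^{1/9}$. Therefore
\begin{equation}\label{eq:four}
 \wt\Pp(D_{ijlm})\lesssim r^4d^{1/18}.
\end{equation}

\emph{Step 3: return to $\Pp$.} Apply \eqref{eq:girsanov} with $q=\gamma^{-1/2}$ and $K=K_1\gamma\log N$. The right-hand sides of \eqref{eq:three} and \eqref{eq:four} exceed $N^{-5}$. So the change of measure costs a factor at most $N^{(5+K_1/\sigma)\sqrt\gamma}$. After summing over the labels, the probability to be estimated is
\[
 \lesssim N^{(5+K_1/\sigma)\sqrt\gamma}\bigl(N^{4\gamma-3/35}+N^{8\gamma-19/360}\bigr).
\]
Since $K_1$ does not depend on $\gamma$ and $19/360>1/25$, the lemma follows for small $\gamma$.
\end{proof}

\subsection{Comparison with the original dynamics}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\gamma$ as above and put $\gamma_T=\gamma/3$. Small values of $N$ are covered by increasing $C_T$. Lemmas~\ref{lem:reference} and \ref{lem:near}--\ref{lem:isolation}, together with Propositions~\ref{prop:field} and~\ref{prop:contact}, give
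\[
 \Pp(\tau<T)\le C_\gamma N^{-\gamma/2}.
\]
On $\{\tau=T\}$ we have $\zeta>T$, and \eqref{eq:main-paths} follows from (S1) and (S3).

We next prove \eqref{eq:main-fluid} on the same event. For fresh $j$, we claim that
\[
 \|u_j-N^{-1}\Phi_a(\cdot-X_j)F_j\|_2\le Cm_1a^{1/2}/N.
\]
Outside $B(X_j,r)$, this follows from \eqref{eq:stokeslet}, \eqref{eq:kernel} and \eqref{eq:kappa}. Inside that ball, use $|\Phi_a|\le C/a$ and
\[
 \|u_j\|_{L^2(B(X_j,r))}\le Cr\|u_j\|_6\le CrN^{-1/2}m_1.
\]
For marked clusters, use $\|u_Q\|_6\le CN^{-1/2}S_Q$. With \eqref{eq:field}, we obtain
\[
 \|u_N-u\|_{L^2(B(y,1))}\le C\bigl(E+a^{1/2}m_1+N^{5\gamma-1/2}(m_1+m_2)\bigr).
\]
The $L^2(0,T)$ norm of the right-hand side is at most $CLa^{1/2}$, which proves \eqref{eq:main-fluid}.

For \eqref{eq:main-TV}, let $Z_i^*$ solve \eqref{eq:reference} with datum $Z_i(0)$, noise $\beta_i$, and the additional drift
\[
 b_i^*=\bigl(\bar w_i-u(t,X_i)\bigr)\ind_{\{t<\tau\wedge\tau_i\}} .
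\]
By pathwise uniqueness, $Z_i^*=Z_i$ on $[0,\tau\wedge\tau_i]$. Proposition~\ref{prop:field} gives $\int_0^T|b_i^*|^2\le CL^2a^2$. By Girsanov's theorem, the law of $(Z_1^*,\dots,Z_k^*)$ has relative entropy at most $CkL^2a^2$ with respect to $\mathbf f^{\otimes k}$. Pinsker's inequality and the coupling inequality yield
\[
 \|\mathbf F_{N,k}-\mathbf f^{\otimes k}\|_{\mathrm{TV}}
 \le C\sqrt k\,La+2\Pp(\tau<T)+2\sum_{i\le k}\sum_{j\ne i}\Pp(A_{ij}).
\]
By Lemma~\ref{lem:pairs}, the last sum is at most $C_\gamma kN^{-1+5\gamma}\le C_\gamma\sqrt k\,N^{-1/2+5\gamma}$. This proves \eqref{eq:main-TV}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
For each $n\ge1$, take the constants of Theorem~\ref{thm:main} uniformly for $\sigma\in[1/n,1]$. Choose a strictly increasing sequence $N_n$ such that $C_TN^{-\gamma_T}\le1/n$ for these constants and all $N\ge N_n$. Set $\sigma_N^*=1/n$ for $N_n\le N<N_{n+1}$, and $\sigma_N^*=1$ for $N<N_1$.

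Along any admissible sequence $\sigma_N$, the errors in \eqref{eq:main-paths} and \eqref{eq:main-fluid} then tend to zero, as does the exceptional probability. It remains to compare the limiting solutions with noise $\sigma_N$ and with noise zero. This is \eqref{eq:sigma-stability}.
\end{proof}

\section{Particle dynamics and lubrication}\label{sec:lub}

\begin{proposition}\label{prop:contact}
Almost surely on $\Omega_0$, we have $\tau<\zeta$.
\end{proposition}

\begin{proof}
In this proof, constants may depend on $N$. On $[0,\tau)$, the velocities are bounded. By \eqref{eq:field}, \eqref{eq:e2}, (S0) and (S5), we also have $\int_0^\tau\|\nabla u_N\|_2^2<\infty$. Only partners can come within distance $r$. It therefore suffices to bound from below the rescaled gap $h=|X_i-X_j|/R-2$ of two partners.

Fix a time at which $h\le1$, and let $n=(X_i-X_j)/|X_i-X_j|$. Use the variable $y=(x-\frac12(X_i+X_j))/R$, with cylindrical coordinates $(s,\vartheta,z)$ about the axis $n$. The gap region is
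\[
 \mathcal G=\{s<\tfrac12,\ |z|<H(s)\},\qquad H(s)=\tfrac h2+1-\sqrt{1-s^2}.
\]
Here $H$ is comparable to $h+s^2$, with $|H'|\le Cs$ and $|H''|\le C$.

Let $P(\xi)=(3\xi-\xi^3)/2$ on $[-1,1]$, extended by $\pm1$ outside, so that $P\in C^{1,1}$. Choose a smooth nondecreasing function $\hat H$ that equals $H$ for $s\le1/2$, is constant for $s\ge3/4$, and satisfies $\hat H\le H$ on $[0,1]$. We take $\hat H-h/2$ independent of $h$. Let $\chi$ be the product of $P(z/\hat H(s))$ with a radial cutoff that equals one for $|y|\le3$ and vanishes for $|y|\ge4$. Set
\[
 \varphi=\tfrac12\operatorname{curl}_y(\chi\,n\times y),\qquad\text{that is,}\qquad
 \varphi_s=-\tfrac s2\partial_z\chi,\quad\varphi_z=\chi+\tfrac s2\partial_s\chi .
\]
Then $\varphi\in\cH$ equals $n$ on $B_i$, equals $-n$ on $B_j$, and vanishes on the other balls. By \eqref{eq:force},
\[
 (F_i-F_j)\cdot n=N\langle u_N,\varphi\rangle.
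\]

Outside $\mathcal G$, the gradient of $\varphi$ is bounded uniformly in $h$. In $\mathcal G$, we have $\partial_z\varphi_s=3sz/(2H^3)$, and all other components of $\nabla\varphi$ are $O(1/H)$. Also, $\int_{\mathcal G}H^{-2}\le C\log(2/h)$. It remains to compute the contribution of $\partial_z\varphi_s$.

Let $u_s$ be the radial component of $u_N$. Its angular average vanishes at $z=\pm H(s)$, where $u_N$ is a rigid field. By incompressibility, the flux through the cylinder of radius $s$ in the gap is
\[
 s\int_0^{2\pi}\!\!\int_{-H}^Hu_s\dd z\dd\vartheta=-\pi s^2(V_i-V_j)\cdot n=-\pi s^2Rh' .
\]
Integration by parts in $z$ therefore gives
\[
 \int_{\mathcal G}\partial_zu_s\,\partial_z\varphi_s\dd y=R\lambda(h)h',\qquad
 \lambda(h)=\frac{3\pi}2\int_0^{1/2}\frac{s^3}{H(s)^3}\dd s\ge\frac ch .
\]
Put $\Gamma(h)=\int_h^1\lambda\ge c\log(1/h)$. We have shown that
\begin{equation}\label{eq:lubrication}
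 \Bigl|(F_i-F_j)\cdot n+NR^2\frac{\dd}{\dd t}\Gamma(h)\Bigr|\le C\sqrt{\log(2/h)}\,\|\nabla u_N\|_2 .
\end{equation}

On the other hand, \eqref{eq:particles} gives
\[
 -(F_i-F_j)\cdot n\dd t=\dd\bigl[(V_i-V_j)\cdot n\bigr]-(V_i-V_j)\cdot n'\dd t-\sqrt{2\sigma}\,n\cdot\dd(\beta_i-\beta_j).
\]
The velocities and $n'$ are bounded, and the martingale has a bounded integrand. Hence the integral of the right-hand side over any subinterval of $[0,\tau)$ is bounded by one almost surely finite random variable.

Initially $h>1$. If $h(t)<1$, integrate \eqref{eq:lubrication} from the last time before $t$ at which $h=1$. With $M(t)=\sup_{[0,t]}\log(2/(h\wedge1))$, we find
\[
 M(t)\le C'\bigl(1+\sqrt{M(t)}\bigr),\qquad t<\tau,
\]
where $C'$ is almost surely finite. Thus $h$ is bounded below on $[0,\tau)$, and the solution extends beyond $\tau$.
\end{proof}

\appendix
\section{The limiting equation}\label{app:limit}

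The arguments here are standard; compare \cite{Ham,Hof2}. We give them in the form needed above.

\begin{proposition}\label{prop:limit}
Let $f_0$ be as in Assumption~\ref{ass:data}, and let $T>0$ and $\sigma\ge0$. Then \eqref{eq:limit} has a unique solution on $[0,T]$. The norms $\|u(t)\|_{W^{1,\infty}}$, $\|\rho_f(t)\|_{L^1\cap L^\infty}$ and $\|j_f(t)\|_{L^1\cap L^\infty}$ are bounded, uniformly for $t\le T$ and bounded $\sigma$. For $\sigma\le1$,
\begin{equation}\label{eq:sigma-stability}
 \sup_{t\le T}\|u-u^0\|_\infty+\E\sup_{t\le T}|\bar Z_i-\bar Z_i^0|\le C\sqrt\sigma .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: a prescribed field.} Let $b(t,x)$ be uniformly Lipschitz in $x$, with $|b|\le B$. Let $Z=(X,V)$ solve \eqref{eq:reference} with $b$ in place of $u$, and let $f$ be its law. The stochastic flow $\psi_t$ has Jacobian $e^{-3t}$, so $f(t,z)=e^{3t}\E f_0(\psi_t^{-1}z)$. In particular, $f\le e^{3T}\|f_0\|_\infty$.

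If $f_0(\psi_t^{-1}(x,v))\ne0$, then $v$ is within $C(1+B)$ of $\sqrt{2\sigma}\int_0^te^{s-t}\dd\beta$. Thus $f$ has Gaussian decay in $v$, uniformly in $x$. It follows that $\rho_f$ and $j_f$ are bounded in $L^1\cap L^\infty$ in terms of $B$.

Let $u[b]\in\cH$ be the Lax--Milgram solution of the second line of \eqref{eq:limit}. Write $\mu_k=\int|v|^kf\dd v$ and $M_k=\int\mu_k\dd x$. Testing with $u=u[b]$ gives
\begin{equation}\label{eq:brinkman}
 \|\nabla u\|_2^2+\int\rho_f|u|^2\le M_2 .
\end{equation}
Hence $j_f-\rho_fu\in L^1\cap L^6$. Convolution with $\Phi$ gives $\|u[b]\|_{W^{1,\infty}}\le C_B$, where $C_B$ does not depend on the Lipschitz constant of $b$.

\emph{Step 2: contraction.} Consider two such fields $b,b'$ with Lipschitz constant at most $C_B$, and two noise strengths $\sigma,\sigma'$. Synchronous coupling gives
\begin{equation}\label{eq:coupling}
 \Bigl\|\sup_{s\le t}|Z-Z'|\Bigr\|_{L^{10}(\Pp)}\le C\int_0^t\|b-b'\|_\infty+C|\sqrt\sigma-\sqrt{\sigma'}| .
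\end{equation}
The difference $w=u[b']-u[b]$ solves $w+\Phi*(\rho_{f'}w)=\omega$, where, with $u=u[b]$,
\[
 \omega(x)=\E\bigl[\Phi(x-X')(V'-u(X'))-\Phi(x-X)(V-u(X))\bigr].
\]
We have $|\Phi(y)-\Phi(y')|\le C|y-y'|(|y|^{-2}+|y'|^{-2})$. Moreover, $\E|x-X|^{-5/2}$ and $\E|x-X'|^{-5/2}$ are bounded. H\"older's inequality with exponents $(10,10,5/4)$ gives
\[
 \|\omega\|_\infty\le C\|Z-Z'\|_{L^{10}(\Pp)}.
\]
Positivity of $\Phi$ implies $\|w\|_{L^2(\rho_{f'})}\le\|\omega\|_\infty$. The Cauchy--Schwarz inequality in the equation for $w$ then gives
\begin{equation}\label{eq:contraction}
 \|u[b']-u[b]\|_\infty\le C\|Z-Z'\|_{L^{10}(\Pp)} .
\end{equation}

Let $\Pi_B$ be the projection of $\R^3$ onto the ball of radius $B$. By \eqref{eq:coupling} and \eqref{eq:contraction}, the map $b\mapsto\Pi_B(u[b])$ is a contraction on this set of fields, for the norm $\sup_te^{-\lambda t}\|b(t)\|_\infty$ with $\lambda$ large. Let $b$ be its fixed point and $u=u[b]$. Note that $|b|\le|u|$.

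\emph{Step 3: removal of the truncation.} We now prove bounds independent of $B$. By \eqref{eq:brinkman}, $M_2'\le C(1+M_2)$, so $M_2$ and $\|u\|_6$ are bounded. For $k\ge2$ and $0\le l\le k$, It\^o's formula and the bound on $\|f\|_\infty$ give
\[
 M_k'\le C(1+M_k)+k\int|u|\mu_{k-1},\qquad\mu_l\le C\mu_k^{(l+3)/(k+3)} .
\]
Consequently, a bound on $\|u\|_{k+3}$ implies a bound on $M_k$.

With $k=3$, we obtain $\rho_f\in L^2$ and $j_f\in L^{3/2}$. Thus $j_f-\rho_fu$ is bounded in $L^1\cap L^{3/2}$, and $u$ is bounded in $L^9$. With $k=6$, we obtain $\rho_f\in L^3$ and $j_f\in L^{9/4}$. Thus $j_f-\rho_fu$ is bounded in $L^1\cap L^2$, and $u$ is bounded in $L^\infty$. If $B$ exceeds this last bound, then $b=u$ and we have a solution.

Uniqueness and \eqref{eq:sigma-stability} follow from \eqref{eq:coupling}, \eqref{eq:contraction} and Gronwall's inequality.
\end{proof}

\end{document}
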